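\documentclass[final,1p,times]{elsarticle}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\longra}{\longrightarrow}
\newcommand{\x}{\times}
\newcommand{\inv}{^{-1}}

\begin{document}

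\begin{frontmatter}

\title{Fixed points of commuting periodic homeomorphisms\\ of any compact absolute retract}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $G$ a finite abelian group, Oliver's criterion (1975) for a smooth fixed-point-free action on a disk is extended to continuous actions on compact absolute retracts of any dimension, such as the Hilbert cube.
Namely, every such action has a fixed point if and only if at most two Sylow subgroups of $G$ are noncyclic.
We deduce the corresponding criterion for compact abelian Lie groups, and for finite abelian groups we determine which families of subgroups can contain all the isotropy groups.
Nothing is assumed about the fixed sets.

The existence of fixed points holds more generally for the product of an abelian $p$-group, a cyclic group, and an arbitrary $q$-group, acting on a compact mod~$p$ acyclic ANR.
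It rests on a congruence between orbit sizes and Euler characteristics in Morava $K$-theory, which we prove by means of Efimov's (2024) localizing invariants of categories of sheaves.
\end{abstract}

\end{frontmatter}

\section*{Introduction}

Let $G$ be a finite group, unless stated otherwise.
All actions are continuous left actions.
For a $G$-space $X$ and a subgroup $H$, write $X^H$ for the \emph{fixed set} and $X_{hH} := EH \x_H X$ for the \emph{Borel construction}.
Write $G_x$ for the \emph{isotropy group} of a point $x$.
Absolute retracts (ARs) and absolute neighborhood retracts (ANRs) are metrizable and \emph{nonequivariant}: the retractions need not respect any action.
A space is \emph{$\F_p$-acyclic} if it has the mod~$p$ singular homology of a point.

Palais (1960) classified the actions of a compact Lie group over a given stratified orbit space \cite{Palais}.
Khan (2019) extended this to proper actions of any Lie group over metrizable orbit spaces of any dimension \cite{Khan}.
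These theorems take the family of isotropy groups as input.
They leave open which families occur for actions on a given space, and the first case of that question is whether an action must have a fixed point.
On a compact AR, cyclic groups have fixed points by Lefschetz (1937), and groups of prime-power order do by Smith (1941) \cite{Lefschetz,Smith}.
Floyd--Richardson (1959) found a fixed-point-free action of $A_5$ on a disk \cite{FR}, and Oliver (1975) determined all finite groups that so act smoothly \cite{Oliver}.
The abelian ones are those with at least three noncyclic Sylow subgroups.

For the remaining groups, the classical proof that fixed points exist computes Euler characteristics of successive fixed sets.
It is unavailable for continuous actions, whose fixed sets need not be ANRs.
Indeed, van~Mill--West (2026) realize every cell-like continuum as the fixed set of a periodic homeomorphism of the Hilbert cube \cite{vMW}.
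Yet the Hilbert cube is the decisive example: Monod--Tamuz--Teryoshin (2026) reduce to it the fixed-point property for nonaffine actions on compact convex sets \cite{MTT}.
We know of no earlier proof that two commuting homeomorphisms of the Hilbert cube, each of period six, have a common fixed point.

Our existence theorem (\ref{thm:fixed}) is that $P \x C \x Q$ has a fixed point on every compact $\F_p$-acyclic ANR, where $P$ is an abelian $p$-group, $C$ is cyclic, and $Q$ is a $q$-group.
Together with Oliver's examples, this solves the fixed-point problem on compact ARs for finite abelian groups, for compact abelian Lie groups, and for countable abelian torsion groups (\ref{thm:final}).
For finite abelian groups it also shows that the possible isotropy families on compact ARs are exactly those possible on disks (\ref{thm:families}).
We do not obtain a classification for all nonabelian groups.

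The proof replaces the Euler characteristic of the fixed set of $A = P \x C$ by an integer $\psi_n(X)$, defined from the Morava $K$-theory of Borel constructions.
Our congruence theorem (\ref{thm:congruence}) says that $\psi_n(X)$ is divisible by any number dividing the sizes of all $Q$-orbits in $X^A$.
To prove it, we map $X$ to a finite classifying complex $Y$ and localize the homology of $X$ over $Y$, in the category of noncommutative motives.
Then we apply the congruence to the cartesian powers of $X$.

Several ideas come from elsewhere.
That Morava $K$-theory detects commuting tuples is due to Hopkins--Kuhn--Ravenel \cite{HKR}, and the groups $P \x C$ occur in the Swan induction of Clausen--Mathew--Naumann--Noel \cite{CMNN}.
Euler characteristics were localized in algebraic $K$-theory by Dwyer--Weiss--Williams \cite{DWW}.
Bartels--Efimov--Nikolaus do so for compact ANRs using dualizable categories; see \cite[\S2]{Harr}.
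Efimov's theorem on sheaves \cite{Efimov} has been made equivariant by Arnone--Mukherjee--Nikolaus \cite{AMN}, though we need only its original form.

\section{Preliminaries}

A \textbf{finite $G$-complex} shall mean a finite simplicial complex with a simplicial $G$-action, such that any element preserving a simplex fixes it pointwise.
Thus each orbit of open simplices has the form $G/H \x \R^j$.
The following is the finite case of the classifying map into a join of orbits \cite{Palais,Khan}.

\begin{prop}[Palais]\label{prop:join}
Let $X$ be a nonempty compact metrizable $G$-space.
There are a finite $G$-complex $Y$ and a $G$-map $f: X \longra Y$ such that the isotropy group of each vertex of $Y$ is the isotropy group of a point of $X$.
\end{prop}

\begin{proof}
Each $x \in X$ has an open $G_x$-invariant neighborhood $S$ with $gS \cap S = \emptyset$ for all $g \notin G_x$.
The tube $GS$ carries the $G$-map to $G/G_x$ that sends $gS$ to $gG_x$.
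Cover $X$ by finitely many tubes, with $G$-maps $\phi_i$ to $G/G_{x_i}$ for $1 \leqslant i \leqslant s$.
Averaging over $G$ gives an invariant partition of unity $\{t_i\}$ subordinate to them.
Take $Y := G/G_{x_1} * \cdots * G/G_{x_s}$ and $f := \sum t_i \phi_i$.
The vertices of a simplex of $Y$ lie in distinct orbits, so $Y$ is a finite $G$-complex.
\end{proof}

Recall that the \textbf{Burnside ring} $\Omega(A)$ of a finite group $A$ is the Grothendieck ring of finite $A$-sets.
Its elements are determined by their \textbf{marks}, the ring homomorphisms $S \longmapsto |S^J|$ for subgroups $J \leqslant A$.
The next element is a multiple of a well-known rational idempotent \cite{Gluck}.

\begin{defn}[Gluck]\label{defn:omega}
Write $\mu$ for the M\"obius function of the lattice of subgroups of $A$.
Define
\[
\omega ~:=~ \sum_{L \leqslant A} |L| \, \mu(L,A) \, [A/L] ~\in~ \Omega(A).
\]
\end{defn}

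\begin{lem}\label{lem:omega}
The element $\omega$ restricts to zero on each proper subgroup of $A$, and $\omega^2 = |A|\,\omega$.
\end{lem}

\begin{proof}
Note $|L| \cdot |(A/L)^J|$ is the number of $a \in A$ with $a\inv J a \leqslant L$.
So the mark of $\omega$ at $J$ is
\[
\sum_{a \in A} ~ \sum_{L \geqslant a\inv J a} \mu(L,A),
\]
which is $|A|$ if $J = A$ and is $0$ otherwise.
Both assertions follow by comparing marks.
\end{proof}

Fix a prime $p$ and an integer $n \geqslant 1$.
Write $k := K(n)$ for \textbf{Morava $K$-theory} at $p$, with a choice of associative ($E_1$) ring structure \cite{Angeltveit}.
Its homotopy ring is the graded field $k_* = \F_p[v^{\pm 1}]$, where $v$ has degree $2(p^n-1)$.
For a $k$-module $M$ with $\pi_* M$ finite-dimensional over $k_*$, write $\chi(M)$ for the dimension of the even part minus that of the odd part.
This defines a homomorphism $\chi: \rK_0(k) \longra \Z$ from the algebraic $K$-group of perfect $k$-modules.
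For a space $Z$, abbreviate $k[Z] := k \otimes \Sigma^\infty_+ Z$, so that $\pi_* k[Z] = K(n)_*(Z)$.

\begin{defn}\label{defn:psi}
Let $X$ be an $A$-space with $K(n)_*(X_{hL})$ finite-dimensional for each $L \leqslant A$.
Its \textbf{primitive Euler characteristic} of height $n$ is the integer
\[
\psi_n(X) ~:=~ \sum_{L \leqslant A} |L| \, \mu(L,A) \, \chi\big(k[X_{hL}]\big).
\]
\end{defn}

For acyclic spaces, it is computed by a case of the character formula of \cite{HKR}.

\begin{lem}[Hopkins--Kuhn--Ravenel]\label{lem:value}
Let $A = P \x C$, with $P$ an abelian $p$-group and $C$ cyclic of order prime to $p$.
Let $X$ be an $\F_p$-acyclic $A$-space.
Then $\psi_n(X)$ is the number of tuples in $A \x P^n$ whose entries generate $A$.
In particular, it is independent of $X$, and it is positive if $n$ elements generate $P$.
\end{lem}

\begin{proof}
By the Serre spectral sequence, $X_{hL} \longra BL$ is a mod~$p$ homology isomorphism.
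By the Atiyah--Hirzebruch spectral sequence, it is a $K(n)$-homology isomorphism.
As $L$ is abelian, $K(n)_*(BL)$ lies in even degrees and has dimension $|L \cap P|^n$ \cite[\S5.4]{HKR}.
Hence $|L|\,\chi(k[X_{hL}])$ counts the tuples in $A \x P^n$ whose entries lie in $L$.
M\"obius inversion gives the formula.
A generator of $C$, followed by $n$ generators of $P$, is a generating tuple.
\end{proof}

\section{The fixed-point property: existence}

\begin{thm}\label{thm:fixed}
Let $p$ and $q$ be distinct primes.
Let $G = P \x C \x Q$, where $P$ is a finite abelian $p$-group, $C$ is a finite cyclic group, and $Q$ is any finite $q$-group.
Then every action of $G$ on a compact $\F_p$-acyclic ANR has a fixed point.
\end{thm}

We deduce this from the following congruence, whose proof occupies Sections \ref{sec:I} and \ref{sec:II}.

\begin{thm}\label{thm:congruence}
Let $p$ and $q$ be distinct primes, and let $n \geqslant 1$.
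Let $A$ be a finite group of order prime to $q$, and let $Q$ be a finite $q$-group.
Let $X$ be a compact ANR with an action of $A \x Q$.
Then the integer $\psi_n(X)$ of the $A$-space $X$ is defined.
If a power $d$ of $q$ divides the cardinality of every $Q$-orbit in $X^A$, then $d$ divides $\psi_n(X)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Absorb the Sylow $p$-subgroup of $C$ into $P$ and its Sylow $q$-subgroup into $Q$.
So we may assume $|C|$ is prime to $pq$.
Write $A := P \x C$, and choose $n \geqslant 1$ such that $n$ elements generate $P$.
Let $e > 0$ be the number of generating tuples in Lemma~\ref{lem:value}.

Suppose $G$ acts without fixed points on a compact $\F_p$-acyclic ANR $X$.
Then each $Q$-orbit in $X^A$ has cardinality divisible by $q$.
Let $m \geqslant 1$.
Since $A$ commutes with $Q$, the group $A \x Q^m$ acts on $X^m$ by
\[
(a, g_1, \ldots, g_m) \cdot (x_1, \ldots, x_m) ~:=~ (a g_1 x_1, \ldots, a g_m x_m).
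\]
The space $X^m$ is again a compact $\F_p$-acyclic ANR.
Each $Q^m$-orbit in $(X^m)^A = (X^A)^m$ is a product of $m$ orbits of $Q$ in $X^A$, so its cardinality is divisible by $q^m$.
By Theorem~\ref{thm:congruence} and Lemma~\ref{lem:value}, $q^m$ divides $\psi_n(X^m) = e$.
This holds for all $m$, a contradiction.
\end{proof}

The powers of $X$ are needed because $q$ may divide $e$ for every $n$.
For example, this happens for $P = (\Z/2)^2$ and $q = 3$.

\subsection{Earlier fixed-point theorems}

The cases $P = Q = 1$ and $P = C = 1$ are classical \cite{Lefschetz,Smith}.

\begin{cor}[Lefschetz, Smith]
Let $G$ be cyclic or of prime-power order.
Every action of $G$ on a compact AR has a fixed point.
\end{cor}

For simplicial actions, Theorem~\ref{thm:fixed} is contained in the necessity half of Oliver's theorem \cite{Oliver}.

\begin{cor}[Oliver]
Let $G$ be as in Theorem~\ref{thm:fixed}.
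Every contractible finite $G$-complex has a fixed point.
\end{cor}

\begin{rem}
The classical argument has three steps.
Smith theory shows that the finite complex $X^P$ is $\F_p$-acyclic, hence rationally acyclic.
Lefschetz' formula shows that $X^{P \x C}$ has Euler characteristic $1$.
Counting simplices shows that $X^G$ has Euler characteristic $1$ modulo $q$.
For a continuous action on the Hilbert cube, the last two steps fail to make sense, since $X^P$ can be any cell-like continuum \cite{vMW}.
In our proof, fixed sets are used only through the sizes of their orbits.
\end{rem}

\subsection{Commuting periodic homeomorphisms}

\begin{cor}\label{cor:commuting}
Let $\Gamma$ be any set of commuting periodic homeomorphisms of a compact AR.
Suppose at most two primes divide the periods of more than one member of $\Gamma$.
Then $\Gamma$ has a common fixed point.
\end{cor}

\begin{proof}
A finite subset of $\Gamma$ generates a finite abelian group with at most two noncyclic Sylow subgroups.
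Such a group has the form $P \x C \x Q$, so it has a fixed point by Theorem~\ref{thm:fixed}.
The closed fixed sets of the members of $\Gamma$ thus have the finite intersection property.
\end{proof}

In particular, two commuting homeomorphisms of periods $a$ and $b$ have a common fixed point whenever $\gcd(a,b)$ has at most two prime divisors.
By Theorem~\ref{thm:Oliver} below, this fails for $a = b = 30$.

\section{The fixed-point property: congruence, I}\label{sec:I}

\subsection{Motives of equivariant sheaves}

From here on, ``category'' means stable $\infty$-category \cite{HA}.
Write $\Sp$ for spectra.
For an $E_1$-ring $R$, write $\Mod_R$ for its modules and $\Perf(R)$ for the compact ones.
Write $\cC^{BH}$ for the category of objects of $\cC$ with $H$-action, so $\Mod_R^{BH} \simeq \Mod_{R[H]}$.

\begin{defn}[Lurie, Efimov]
A presentable category is \textbf{dualizable} if it is a retract, by colimit-preserving functors, of a compactly generated one.
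A functor between such categories is \textbf{strongly continuous} if it has a right adjoint that preserves colimits.
A sequence $\cC' \longra \cC \longra \cC''$ of strongly continuous functors is \textbf{exact} if the first is fully faithful and the second identifies $\cC''$ with the quotient $\cC/\cC'$.
\end{defn}

Strongly continuous functors preserve compact objects.
Conversely, a colimit-preserving functor between compactly generated categories that preserves compact objects is strongly continuous.
Tensoring with a dualizable category preserves strong continuity.

For a locally compact Hausdorff space $Z$ and a dualizable category $\cC$, the category of sheaves $\Shv(Z;\cC) \simeq \Shv(Z;\Sp) \otimes \cC$ is dualizable.
We use the following facts about the universal localizing invariant that preserves filtered colimits.
Its construction and (d) are in \cite[Theorem~9.8]{BGT}, and (c) is in \cite[Theorem~5.18]{HSS}.
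Its extension to dualizable categories, with (a) and (b), is given by the first two theorems of the introduction of \cite{Efimov}.

\begin{thm}[Blumberg--Gepner--Tabuada, Efimov]\label{thm:motives}
There are a presentably symmetric monoidal category $\Mot$, with unit $\one$, and a functor $U$ from dualizable categories and strongly continuous functors to $\Mot$, with these properties.
\begin{enumerate}
\item[(a)] $U$ takes exact sequences to cofiber sequences.
\item[(b)] $U(\Shv(\R^j;\cC)) \simeq \Sigma^{-j} U(\cC)$ for each dualizable $\cC$ and each $j \geqslant 0$.
\item[(c)] $U$ is symmetric monoidal on compactly generated categories.
\item[(d)] For $\cC$ compactly generated, $[\one, \Sigma^j U(\cC)]$ is the nonconnective algebraic $K$-group $\rK_{-j}$ of its compact objects.
The morphism induced by the functor $\Sp \longra \cC$ that sends the sphere to a compact object $c$ is the class of $c$.
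\end{enumerate}
\end{thm}

Here $[-,-]$ denotes homotopy classes of morphisms.
We abbreviate $U(R) := U(\Mod_R)$.
A compact object $c$ of any dualizable $\cC$ determines a morphism $[c]: \one \longra U(\cC)$ as in (d).
By (a), $U$ takes finite products to direct sums.
Hence $U(F \oplus F') = U(F) + U(F')$ for strongly continuous functors $F$ and $F'$.

\begin{defn}\label{defn:sheaves}
For a locally compact Hausdorff $G$-space $Z$, the category of \textbf{equivariant sheaves} is the category of homotopy fixed points
\[
\Shv_G(Z;\cC) ~:=~ \Shv(Z;\cC)^{hG}.
\]
\end{defn}

This limit over $BG$ is also the colimit in presentable categories, so it is dualizable \cite{Efimov}; see also \cite[Remark~9.4]{AMN}.
Colimits in it are computed on underlying sheaves, and equivariant adjunctions pass to homotopy fixed points.
So a $G$-equivariant strongly continuous functor induces a strongly continuous functor on homotopy fixed points.
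The usual properties of sheaves therefore give the following.
\begin{enumerate}
\item[(S1)] If $F \subseteq Z$ is closed and invariant, then extension by zero $j_!$ and restriction $i^*$ form an exact sequence
\[
\Shv_G(Z-F;\cC) \longra \Shv_G(Z;\cC) \longra \Shv_G(F;\cC).
\]
\item[(S2)] Restriction gives an equivalence $\Shv_G(G/H \x \R^j;\cC) \simeq \Shv(\R^j;\cC^{BH})$.
\item[(S3)] If $Z$ is compact, then the constant-sheaf functor $\cC^{BG} \longra \Shv_G(Z;\cC) ~;~ M \longmapsto M_Z$ is strongly continuous.
\end{enumerate}

\subsection{Actions of $q$-groups}

Fix a prime $q \neq p$.
Write $\Lambda := \mathbb{S}[1/q]$ for the sphere spectrum with $q$ inverted.
The goal of this section is a divisibility property shared by \emph{all} morphisms out of a certain motive.

\begin{prop}\label{prop:divisible}
Let $Q$ be a finite $q$-group.
Let $Z$ be a finite $Q$-complex, and let $d$ divide the cardinality of the orbit of each vertex.
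For any morphism
\[
\theta: U(\Shv_Q(Z;\Mod_\Lambda)) \longra U(k),
\]
the integer $\chi\big(\theta \circ [\Lambda[Q]_Z]\big)$ is divisible by $d$.
\end{prop}

The constant sheaf $\Lambda[Q]_Z$ is compact by (S3).
We first prove two lemmas.
The first is a standard application of the theorem of Antieau--Gepner--Heller.

\begin{lem}\label{lem:negative}
Let $H$ be a finite group of order prime to $p$.
Then $\rK_{-j}(k[H]) = 0$ for all $j \geqslant 1$.
\end{lem}

\begin{proof}
Let $R := (\tau_{\geqslant 0} k)[H]$ be the group ring over the connective cover of $k$.
Then $\pi_* R = \F_p[H][v]$ with $v$ central, and $k[H] = R[v\inv]$.
The negative $K$-groups of a connective ring are those of its $\pi_0$ \cite[Theorem~9.53]{BGT}.
As $\F_p[H]$ is semisimple, $\rK_{-j}(R) = 0$ for all $j \geqslant 1$.

Let $\cT \subset \Perf(R)$ consist of the modules whose homotopy is $v$-power torsion.
Inverting $v$ gives a fiber sequence of nonconnective $K$-theory spectra \cite[\S7.2.3]{HA} \cite{ABG}:
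\[
\rK(\cT) \longra \rK(R) \longra \rK(k[H]).
\]
We claim $\cT$ consists of the $R$-modules $M$ with $\pi_* M$ finite in total.
If $M \in \cT$, then $\pi_* M$ is finitely generated over the noetherian ring $\pi_* R$ and is $v$-power torsion, hence finite.
Conversely, if $\pi_* M$ is finite, then $M$ is a finite extension of shifts of Eilenberg--Mac\,Lane modules on finite $\F_p[H]$-modules.
By semisimplicity, each of these is a retract of a finite sum of copies of the perfect module $R/v$.
This proves the claim.

So the Postnikov $t$-structure restricts to a bounded $t$-structure on $\cT$.
Its heart, the category of finite $\F_p[H]$-modules, is noetherian.
These two conditions imply $\rK_{-j}(\cT) = 0$ for all $j \geqslant 1$ \cite[Theorem~1.2]{AGH}.
The exact sequence $\rK_{-j}(R) \longra \rK_{-j}(k[H]) \longra \rK_{-j-1}(\cT)$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:vanish}
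Let $H$ be a finite $q$-group.
Then $[\Sigma^{-j} U(\Lambda[H]), U(k)] = 0$ for all $j \geqslant 1$.
\end{lem}

\begin{proof}
Since $\Lambda \otimes \Lambda \simeq \Lambda$, by \ref{thm:motives}(c) the motive $U(\Lambda)$ is an idempotent commutative algebra.
So its modules form a full subcategory of $\Mot$, which is symmetric monoidal with unit $U(\Lambda)$, and $[U(\Lambda),N] = [\one,N]$ for each $N$ in it \cite[\S4.8.2]{HA}.
This subcategory contains $U(R)$ whenever $q$ is invertible in $\pi_0 R$.
In particular it contains $U(\Lambda[H])$ and $U(k)$.

The $\Lambda$-algebra $\Lambda[H]$ is \emph{proper}, meaning perfect as a $\Lambda$-module.
It is also \emph{smooth}, meaning perfect as a bimodule over itself.
Indeed, the composite $\Lambda \longra \Lambda[H] \longra \Lambda$ of the diagonal and the augmentation is multiplication by the unit $|H|$ on homotopy groups.
So the trivial module $\Lambda$ is a retract of $\Lambda[H]$.
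Inducing along the diagonal $H \longra H \x H$ shows that the bimodule $\Lambda[H]$ is a retract of $\Lambda[H \x H]$.

Hence $\Perf(\Lambda[H])$ is dualizable among small idempotent-complete $\Lambda$-linear categories, with dual $\Perf(\Lambda[H]^\op)$ \cite[Theorem~3.15]{AG}.
By \ref{thm:motives}(c), $U(\Lambda[H])$ is a dualizable $U(\Lambda)$-module, with dual $U(\Lambda[H]^\op)$.
Inversion in $H$ identifies $\Lambda[H]^\op$ with $\Lambda[H]$.
Therefore
\[
[U(\Lambda[H]), \Sigma^j U(k)] ~\cong~ [U(\Lambda), \Sigma^j U(\Lambda[H] \otimes k)] ~\cong~ \rK_{-j}(k[H]),
\]
which is zero by Lemma~\ref{lem:negative}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divisible}]
Abbreviate $N(-) := U(\Shv_Q(-;\Mod_\Lambda))$, and write $Z_j$ for the $j$-skeleton of $Z$.
Let $j \geqslant 1$.
By (S1) and \ref{thm:motives}(a), there is an exact sequence
\[
[N(Z_{j-1}), U(k)] \longra [N(Z_j), U(k)] \longra [N(Z_j - Z_{j-1}), U(k)].
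\]
By (S2) and \ref{thm:motives}(b), $N(Z_j - Z_{j-1})$ is a finite sum of motives $\Sigma^{-j} U(\Lambda[H])$ with $H \leqslant Q$.
So the last group is zero by Lemma~\ref{lem:vanish}.
By induction, $\theta$ factors through the restriction $N(Z) \longra N(Z_0)$.

Write $Z_0 = \bigsqcup_i Q/H_i$.
Then $\Shv_Q(Z_0;\Mod_\Lambda) \simeq \prod_i \Mod_{\Lambda[H_i]}$.
In the $i$-th factor, the restriction of $\Lambda[Q]_Z$ is a direct sum of $[Q:H_i]$ copies of $\Lambda[H_i]$.
As $d$ divides each index $[Q:H_i]$, the image of $[\Lambda[Q]_Z]$ in $[\one, N(Z_0)]$ is divisible by $d$.
Hence so is its image under $\chi$.
\end{proof}

\section{The fixed-point property: congruence, II}\label{sec:II}

Throughout this section, $X$ is a compact ANR with an action of a finite group $G$, and $f: X \longra Y$ is a $G$-map to a finite $G$-complex.

\subsection{Homology of an ANR over a complex}

The next lemma is the only place where we use that $X$ is an ANR.
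Its proof uses only nonequivariant properties of $X$.
Compare the Bartels--Nikolaus assembly functor \cite[\S2]{Harr}.

\begin{lem}\label{lem:T}
There is a strongly continuous functor $T: \Shv_G(Y;\Mod_k) \longra \Mod_k$ such that
\[
T(M_Y) ~\simeq~ (M \otimes \Sigma^\infty_+ X)_{hG} \quad\text{for all } M \in \Mod_k^{BG}.
\]
\end{lem}

\begin{proof}
To each open $V \subseteq Y$ assign the suspension spectrum $c(V) := \Sigma^\infty_+ f\inv V$ of the singular complex of its preimage.
This is a cosheaf, by Lurie's Seifert--van~Kampen theorem \cite[A.3.1]{HA}.
So it extends to a colimit-preserving functor $T_0: \Shv(Y;\Sp) \longra \Sp$ that takes the sheaf represented by $V$ to $c(V)$.
Its right adjoint $\rho$ takes a spectrum $E$ to the sheaf of mapping spectra $V \longmapsto \mathrm{map}(c(V),E)$.

We show that $\rho$ preserves colimits.
As $\rho$ is exact, it suffices to consider direct sums.
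As $Y$ is a finite complex, equivalences of sheaves on $Y$ are detected on stalks \cite[7.2.1.12, 7.2.3.6]{HTT}.
Fix $y \in Y$ and a basis of open neighborhoods $V_1, V_2, \ldots$ of $y$ with $\overline{V_{i+1}} \subset V_i$.
The open set $f\inv V_i$ is an ANR, so it has the homotopy type of a CW complex \cite{Milnor}.
It contains the compact set $f\inv \overline{V_{i+1}}$.
Hence the inclusion $f\inv V_{i+1} \longra f\inv V_i$ factors up to homotopy through a finite complex $W_i$.
Therefore, naturally in $E$,
\[
\pi_{-*} (\rho E)_y ~\cong~ \varinjlim_i E^*(f\inv V_i) ~\cong~ \varinjlim_i E^*(W_i).
\]
The last expression preserves direct sums in $E$.
Thus $T_0$ is strongly continuous.

Since $f$ is equivariant and the singular complex is functorial, the cosheaf $c$ is $G$-equivariant.
So $T_0$ is $G$-equivariant, for the trivial action on $\Sp$.
Tensor it with $\Mod_k$ and take homotopy fixed points.
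This gives a strongly continuous functor $\Shv_G(Y;\Mod_k) \longra \Mod_k^{BG}$, which takes $M_Y$ to $M \otimes c(Y) = M \otimes \Sigma^\infty_+ X$ with the diagonal action.
Define $T$ by composing with homotopy orbits $(-)_{hG}$.
That functor is strongly continuous, since its right adjoint equips a module with the trivial action.
\end{proof}

The next lemma is the reason for using Morava $K$-theory.
It is false for mod~$p$ homology when $p$ divides $|L|$.

\begin{lem}[Greenlees--Sadofsky]\label{lem:compact}
For any finite group $L$, the module $k$ with trivial action is compact in $\Mod_k^{BL}$.
\end{lem}

\begin{proof}
This object corepresents $M \longmapsto M^{hL}$.
The cofiber of the norm $M_{hL} \longra M^{hL}$ is the Tate construction $M^{tL}$.
It is a module over $k^{tL}$, because the Tate construction is lax monoidal \cite[I.3.1]{NS}.
But $k^{tL} \simeq 0$ \cite[Theorem~1.1]{GS}.
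So $M^{hL} \simeq M_{hL}$, which preserves colimits in $M$.
\end{proof}

\begin{cor}\label{cor:finite}
For each $L \leqslant G$, the sheaf $k[G/L]_Y$ is compact, and $T$ takes it to $k[X_{hL}]$.
In particular, $K(n)_*(X_{hL})$ is finite-dimensional.
\end{cor}

\begin{proof}
Induction from $L$ to $G$ is strongly continuous, since its right adjoint is restriction.
So $k[G/L]$ is compact by Lemma~\ref{lem:compact}, and $k[G/L]_Y$ is compact by (S3).
Now use Lemma~\ref{lem:T} and $(G/L \x X)_{hG} \simeq X_{hL}$.
\end{proof}

\subsection{Localization to the fixed complex}

Now let $G = A \x Q$, with $Q$ a $q$-group and $|A|$ prime to $q$.
Regard $\omega$ (\ref{defn:omega}) as an element of $\Omega(G)$, through the projection $G \longra A$.
For each locally closed invariant subset $Z \subseteq Y$, abbreviate
\[
M(Z) ~:=~ U(\Shv_G(Z;\Mod_k)).
\]

A finite $G$-set $S$ defines an endofunctor of $\Shv_G(Z;\Mod_k)$, by tensoring with $\Sigma^\infty_+ S$.
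It is its own right adjoint, hence strongly continuous.
Disjoint unions of $G$-sets give direct sums of functors, and products give composites.
Thus we obtain a ring homomorphism
\[
\Omega(G) \longra [M(Z), M(Z)].
\]
These endofunctors commute with $j_!$, with $i^*$, and with the formation of constant sheaves.
The following is a motivic form of the usual localization theorem for the Burnside ring \cite[Chapter~IV]{tomDieck}.

\begin{lem}\label{lem:localize}
For any morphism $\tau: M(Y) \longra U(k)$, there exist an integer $r \geqslant 1$ and a morphism $\tau': M(Y^A) \longra U(k)$ such that
\[
\tau \circ \omega^r ~=~ \tau' \circ U(i^*),
\]
where $i^*$ is restriction to the subcomplex $Y^A$.
\end{lem}

\begin{proof}
First consider an orbit of open simplices $D \approx G/H \x \R^j$ in $Y - Y^A$.
Since $|A|$ and $|Q|$ are coprime, $H = (H \cap A) \x (H \cap Q)$.
Since $H$ does not contain $A$, its projection to $A$ is a proper subgroup.
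Write $\omega = [S_+] - [S_-]$ for finite $G$-sets $S_\pm$.
By Lemma~\ref{lem:omega}, $S_+$ and $S_-$ are isomorphic as $H$-sets.
So by (S2) they define equivalent endofunctors of $\Shv_G(D;\Mod_k)$.
Thus $\omega$ acts by zero on $M(D)$.

List the orbits $D_1, \ldots, D_s$ of open simplices in $Y - Y^A$, in order of nondecreasing dimension.
Write $O_t := D_1 \cup \cdots \cup D_t$, with $O_0 = \emptyset$.
Then $O_{t-1}$ is closed in $O_t$.
By (S1) and \ref{thm:motives}(a), we have an exact sequence of $\Omega(G)$-modules
\[
[M(O_{t-1}), U(k)] \longra [M(O_t), U(k)] \longra [M(D_t), U(k)].
\]
By induction, $\omega^t$ annihilates $[M(O_t), U(k)]$.
Take $r := s+1$.
Then $\tau \circ \omega^r$ has image zero in the last term of the exact sequence
\[
[M(Y^A), U(k)] \longra [M(Y), U(k)] \longra [M(Y-Y^A), U(k)].
\]
So it comes from an element $\tau'$ of the first term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruence}]
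If $X$ is empty, then $\psi_n(X) = 0$.
Otherwise, choose $f: X \longra Y$ by Proposition~\ref{prop:join}, for $G = A \x Q$.
By Corollary~\ref{cor:finite}, $\psi_n(X)$ is defined.
A vertex of $Y^A$ has the same isotropy group as some point of $X$, which then lies in $X^A$.
So $d$ divides the cardinality of the $Q$-orbit of each vertex of $Y^A$.

Let $\tau := U(T)$, with $T$ from Lemma~\ref{lem:T}.
Obtain $r$ and $\tau'$ from Lemma~\ref{lem:localize}.
Consider the functor
\[
\Mod_\Lambda \longra \Mod_k^{BA} ~;~ N \longmapsto k \otimes N \text{ with trivial action}.
\]
It takes the compact generator $\Lambda$ to $k$, as $q$ is invertible in $k_*$.
So it is strongly continuous, by Lemma~\ref{lem:compact}.
Since $A$ acts trivially on $Y^A$, it induces a strongly continuous functor
\[
\iota: \Shv_Q(Y^A;\Mod_\Lambda) \longra \Shv_Q(Y^A;\Mod_k^{BA}) ~\simeq~ \Shv_G(Y^A;\Mod_k).
\]
This takes the constant sheaf $\Lambda[Q]_{Y^A}$ to $k[G/A]_{Y^A} = i^*\, k[G/A]_Y$.
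Put $\theta := \tau' \circ U(\iota)$.
As $\omega^r = |A|^{r-1} \omega$ by Lemma~\ref{lem:omega}, we find
\[
\theta \circ [\Lambda[Q]_{Y^A}]
~=~ \tau \circ \omega^r \circ [k[G/A]_Y]
~=~ |A|^{r-1} \; \tau \circ \omega \circ [k[G/A]_Y].
\]
For each $L \leqslant A$, the $G$-set $A/L \x G/A$ is isomorphic to $G/L$.
Hence, by Corollary~\ref{cor:finite},
\[
\chi\big(\theta \circ [\Lambda[Q]_{Y^A}]\big)
~=~ |A|^{r-1} \sum_{L \leqslant A} |L| \, \mu(L,A) \, \chi\big(k[X_{hL}]\big)
~=~ |A|^{r-1} \, \psi_n(X).
\]
By Proposition~\ref{prop:divisible}, $d$ divides the left side.
Since $|A|$ is prime to $q$, it follows that $d$ divides $\psi_n(X)$.
\end{proof}

\section{The fixed-point property: classification}

The converse of Theorem~\ref{thm:fixed} for abelian groups comes from the abelian case of \cite[Theorem~7]{Oliver}.

\begin{thm}[Oliver]\label{thm:Oliver}
A finite abelian group has a smooth fixed-point-free action on some closed disk if and only if it has at least three noncyclic Sylow subgroups.
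\end{thm}

We pass from subgroups to the whole group by \textbf{coinduction}.
For $H \leqslant G$ and an $H$-space $D$, write $\mathrm{Map}_H(G,D)$ for the space of functions $\phi: G \longra D$ with $\phi(hg) = h\,\phi(g)$ for all $h \in H$.
The group $G$ acts on it by right translation.
It is homeomorphic to a product of $[G:H]$ copies of $D$.
Evaluation at $1$ is an $H$-map to $D$, so $\mathrm{Map}_H(G,D)$ has no $H$-fixed point if $D$ has none.

Recall that a \textbf{family} is a nonempty set of subgroups closed under conjugation and passage to subgroups.
By Proposition~\ref{prop:join}, a compact metrizable $G$-space has isotropy in a family $\cF$ exactly when it admits a $G$-map to the classifying space $E_\cF G$.

\begin{thm}\label{thm:families}
Let $G$ be a finite abelian group, and let $\cF$ be a family of subgroups.
The following are equivalent.
\begin{enumerate}
\item[(1)] $G$ acts on some compact AR with all isotropy groups in $\cF$.
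\item[(2)] $G$ acts on the Hilbert cube with all isotropy groups in $\cF$.
\item[(3)] $G$ acts on some closed disk with all isotropy groups in $\cF$.
\item[(4)] $\cF$ contains every subgroup of $G$ that has at most two noncyclic Sylow subgroups.
\end{enumerate}
\end{thm}

\begin{proof}
For $(3) \Rightarrow (2)$, multiply by the Hilbert cube with trivial action.
The implication $(2) \Rightarrow (1)$ is clear.
For $(1) \Rightarrow (4)$, each subgroup in (4) has a fixed point by Theorem~\ref{thm:fixed}, so it lies in an isotropy group.

Assume (4).
For each $H \leqslant G$ with at least three noncyclic Sylow subgroups, choose a disk $D_H$ with a fixed-point-free $H$-action (\ref{thm:Oliver}).
The finite product $\prod_H \mathrm{Map}_H(G,D_H)$ is homeomorphic to a disk, and no such $H$ fixes a point of it.
So each isotropy group has at most two noncyclic Sylow subgroups, hence lies in $\cF$.
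\end{proof}

Say that a topological group has the \textbf{fixed-point property} if each of its actions on a compact AR has a fixed point.
We finish with the classification.

\begin{thm}\label{thm:final}
A finite abelian group has the fixed-point property if and only if at most two of its Sylow subgroups are noncyclic.
A compact abelian Lie group has it if and only if its group of components does.
A countable discrete abelian torsion group has it if and only if all of its finite subgroups do.
In each case, a group without the property acts on the Hilbert cube with no fixed point.
\end{thm}

\begin{proof}
For finite groups, apply Theorem~\ref{thm:families} to the family of proper subgroups; the trivial group is clear.

A compact abelian Lie group is a product $G = \mathbb{T} \x F$ of a torus and its finite group of components.
If $F$ lacks the property, then $G$ acts through $F$ on the Hilbert cube without fixed points.
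Otherwise, choose distinct primes $p$ and $q$ such that all other Sylow subgroups of $F$ are cyclic.
Let $G$ act on a compact AR $X$.
Write $G_j := \{ t \in \mathbb{T} ~|~ t^{p^j} = 1 \} \x F$.
By Theorem~\ref{thm:fixed}, the nested compact sets $X^{G_j}$ are nonempty.
A point of their intersection is fixed by the dense subgroup $\bigcup_j G_j$, hence by $G$.

Finally, let $G$ be a countable abelian torsion group.
It is the directed union of its finite subgroups.
If they all have the property, then so does $G$, by compactness.
If a finite subgroup $H$ lacks it, then $H$ acts without fixed points on a Hilbert cube $D$.
Then $\mathrm{Map}_H(G,D)$ is a countable product of Hilbert cubes, hence a Hilbert cube, and $G$ has no fixed point on it.
\end{proof}

\begin{rem}
Theorem~\ref{thm:fixed} includes nonabelian groups, since $Q$ is arbitrary.
However, its proof needs $Q$ to commute with $P \x C$ in order to form the action on $X^m$.
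So it does not decide the fixed-point property for groups such as $A_4$, which has a fixed point in every smooth action on a disk \cite{Oliver}.
\end{rem}

\end{document}
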